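\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,indentfirst,hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{OQ}{Open question}
\numberwithin{equation}{section}

\newcommand{\bls}{\noindent{\tiny$\blacksquare$}\ }
\newcommand{\DT}{{\sf DTIME}}
\newcommand{\NT}{{\sf NTIME}}
\newcommand{\ST}{\Sigma_2{\sf TIME}}
\newcommand{\Anc}{{\sf Anc}}

\title{Iterated foldings of a line and their segregators:\\ determinism versus nondeterminism beyond $\log^*$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The computation of a multitape Turing machine is described by a line, the time, folded by a bounded number of non-crossing systems of arcs. In 1983, Paul, Pippenger, Szemer\'edi and Trotter proved that these multi-pushdown graphs have segregators of size $O(n/\log^*n)$. They deduced that nondeterministic linear time is stronger than deterministic linear time. To our knowledge, the function $\log^*$ has not been improved since.

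We show that the optimal size of segregators in $r$-pushdown graphs is $n/(\log\log n)^{\Theta(1/r)}$. The upper bound holds for every $r$, and the lower bound for every large enough $r$. The upper bound comes from a sequence of labeled forests, each built from the labels of the previous one. It shows that deleting an arbitrarily small fraction of the edges leaves a graph of bounded depth.

As a consequence, some language in $\NT(n)$ cannot be decided in time $O(n(\log\log n)^{c/k})$ by any deterministic $k$-tape machine. In particular $\DT(t)\neq\NT(t)$ whenever $n\le t(n)\le n(\log\log n)^{o(1)}$. The previous range ended at about $n\sqrt{\log^*n}$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Presentation of the problem and of the main objects}

How long must a deterministic Turing machine run in order to do what a nondeterministic one does in linear time?

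The expected answer is ``exponentially long''. What has been proved for multitape machines is far more modest. Paul, Pippenger, Szemer\'edi and Trotter \cite{PPST} showed that $\DT(n)\ne\NT(n)$, and Santhanam \cite{San} extended the separation to time bounds up to about $n\sqrt{\log^*n}$. Both results rest on a theorem about graphs, which is where the iterated logarithm comes from.
\medskip

\noindent{\bf Which graphs?} Place the steps of a computation on a line, and draw an arc from the step at which a symbol is written to the step at which it is next read. The arcs produced by a pushdown store do not cross, and a tape behaves as two such stores. A line equipped with $r$ non-crossing systems of this kind is an \emph{$r$-pushdown graph}. An \emph{$M$-segregator} is a set of vertices after whose removal every vertex has at most $M$ ancestors. The theorem of \cite{PPST} provides, for fixed $r$, an $O(n/\log^*n)$-segregator of size $O(n/\log^*n)$.

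Smaller segregators give stronger separations, and their optimal size has remained open. For instance, Santhanam \cite{San} showed that a bound $o(n/\log n)$ would separate $\DT(n\log n)$ from $\NT(n\log n)$. We settle the segregator problem, up to an absolute constant factor in an exponent.
\medskip

\bls From any $r$-pushdown graph one can delete a fraction $\varepsilon$ of the edges so that all the remaining directed paths have length bounded in terms of $r$ and $\varepsilon$ only (Theorem \ref{theo:depth}).

\bls There are $M$-segregators of size $O(n/(\log\log M)^{1/(4r+1)})$. For large $r$, some graphs require size $n/(\log\log M)^{O(1/r)}$, even when $M=n/2$ (Theorem \ref{theo:seg}). In particular, the hypothesis of Santhanam's conditional result is false.

\bls Deterministic $k$-tape machines need more than $n(\log\log n)^{c/k}$ steps for some language in $\NT(n)$ (Theorem \ref{theo:sep}). For example, $\DT(n\log\log\log n)\neq\NT(n\log\log\log n)$.

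\subsection{Cutting a folded line to get a shallow graph?}

This section is informal. Our construction resembles the \emph{feuilletages} of Lionni and Marckert \cite{LM}. There, a circle folded by one non-crossing partition is a tree, a second folding gives a planar map, and further foldings leave the planar world. The resulting object remains tractable because it is encoded by a bounded number of labeled trees. The labels change by at most one along an edge, and the labels of each tree determine the next tree. We use none of the theorems of \cite{LM}, and our foldings are neither random nor nested, but our labeled forests have a similar structure.

We first attach to the folded line a binary tree of intervals, and place each arc at the smallest interval containing it. The non-crossing condition allows us to choose the tree so that each interval is touched by arcs from only $D=4r+1$ larger intervals. Linking every interval to the largest of these gives a first forest. Its height function is a labeling, which we use to define a second forest, and so on. After $D$ iterations nothing is left.

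We then cut each labeling at one residue modulo $K$. This costs a fraction $D/K$ of the arcs. A surviving path is obtained by recursive splitting in two, with a recursion of height at most $K^D$. Its length is thus less than $2^{K^D}$, and the number of ancestors of a vertex is at most doubly exponential in $K^D$. Our lower bound shows that both exponentials are needed, and that $D$ must grow linearly with $r$.

\subsection{Contents of the paper}

\paragraph{Convention.} {\it Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. Paths are always directed.}
\medskip

In Sec.~\ref{sec:fold} we define the iterated forests and state the depth reduction theorem. Sec.~\ref{sec:deep} presents a family of foldings that stay deep after many deletions. The results on segregators and on Turing machines are stated in Sec.~\ref{sec:seg}. All the proofs are in Sec.~\ref{sec:proofs}.

\subsection{Earlier work and comments on the approach}

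Depth reduction by edge deletion goes back to Erd\H os, Graham and Szemer\'edi \cite{EGS} and to Valiant \cite{Val}, who classify the edges by means of a fixed hierarchy of intervals. Valiant obtained bounded depth for series-parallel graphs (see Calabro \cite{Cal}), which covers the case of a single folding. For general graphs of bounded degree this is impossible (Schnitger \cite{Sch}). For several foldings, one could hope to use small separators, a question studied by Galil, Kannan and Szemer\'edi \cite{GKS}. But multi-pushdown graphs can be expanders, as Dvir and Wigderson \cite{DW} deduced from the monotone expanders of Bourgain and Yehudayoff \cite{BY}. We use these expanders in our lower bound.

The two ingredients of our upper bound have known ancestors. Merging consecutive intervals while keeping a bounded number of neighbors is the decomposition of Guillemot and Marx \cite{GM}, which led to twin-width \cite{BKTW}. Our labelings are an ordered version of the breadth-first layering of a chordal graph, which lowers the clique number by one (see Dujmovi\'c, Morin and Wood \cite{DMW}). Deleting a residue class of layers is Baker's technique \cite{Bak}, and related fragility bounds for graphs of bounded treewidth are due to Dvo\v r\'ak and Sereni \cite{DS}. The new point is that the merging process produces an auxiliary chordal graph which controls the directed paths of the original graph, even when the latter is an expander.

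\subsection{Motivation from complexity theory}

A segregator is a short certificate for a deterministic computation: once the data at its vertices have been guessed, any part of the computation can be checked quickly. This gives a speed-up using a bounded number of alternations, and then a separation by diagonalization. That argument is due to \cite{PPST}, with refinements by Gupta \cite{Gup} and Santhanam \cite{San}. We write it out because our exponent depends on the number of tapes, which therefore has to be tracked.

Larger savings are known when the simulation is measured in space \cite{HPV,Wil}, or may use unboundedly many alternations \cite{DT}. We know of no way to deduce a separation of determinism from nondeterminism from them.

\section{Folded lines and iterated labeled forests}\label{sec:fold}

\subsection{Folded lines}

An \emph{ordered graph} has vertex set $[n]$ and edges $(u,v)$ with $u<v$, directed from the tail $u$ to the head $v$. Two edges $(u,v)$ and $(u',v')$ \emph{cross} if $u<u'<v<v'$ or $u'<u<v'<v$. A \emph{page} is a set of pairwise non-crossing edges. The \emph{spine} is the set of edges $(u,u+1)$.

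\begin{defi}
Let $r\ge1$. An $r$-page graph is an ordered graph whose edges are covered by the spine and $r$ pages. It is an $r$-pushdown graph if it contains the spine, and if the pages can be chosen so that every vertex is the head of at most one edge of each page.
\end{defi}

\subsection{The tree of intervals}

Start from the partition of $[n]$ into singletons, and merge two consecutive intervals at a time until a single interval remains. The $n-1$ intervals created are the \emph{nodes} of a \emph{tree of intervals}. Any two nodes are nested or disjoint.

For an edge $e$ of an ordered graph $G$, let $\nu(e)$ be the smallest node containing both ends of $e$. We define a directed graph $\Gamma$ on the set of nodes by
\begin{equation}\label{eq:Gamma}
I\to I'\quad\Longleftrightarrow\quad I\supsetneq I'\text{ and some edge $e$ with $\nu(e)=I$ has an end in $I'$}.
\end{equation}
From now on, we speak of the \emph{edges} of $G$ and of the \emph{arcs} of $\Gamma$.

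\begin{pro}\label{pro:tree}
Every $r$-page graph has a tree of intervals for which all the in-degrees of $\Gamma$ are at most $D:=4r+1$.
\end{pro}

\subsection{Iteration of labeled forests}

Fix a tree of intervals as in Proposition \ref{pro:tree}.

\begin{defi}
Set $\Gamma_1=\Gamma$. For $j\ge1$, given $\Gamma_j$:
\begin{itemize}
\item[(i)] $F_j$ is the forest in which the parent of a node is its largest in-neighbor in $\Gamma_j$, the nodes without in-neighbors being the roots;
\item[(ii)] the label $\lambda_j(I)$ is the distance in $F_j$ from $I$ to the root of its tree;
\item[(iii)] $\Gamma_{j+1}$ has the same nodes as $\Gamma_j$, and keeps the arcs $I\to I'$ of $\Gamma_j$ for which $\lambda_j(I)=\lambda_j(I')$.
\end{itemize}
\end{defi}

\begin{pro}\label{pro:forests}
For every arc $I\to I'$ of $\Gamma_j$, we have $\lambda_j(I')-\lambda_j(I)\in\{0,1\}$. The graph $\Gamma_{D+1}$ has no arcs.
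\end{pro}

\begin{theo}\label{theo:depth}
Let $G$ be an $r$-page graph with $m$ edges, let $D=4r+1$, and let $K\geq 2$ be an integer. One can delete at most $Dm/K$ edges of $G$ so that every remaining path has fewer than $2^{K^D}$ edges.
\end{theo}

These three statements are proved in Sec.~\ref{sec:p1} and \ref{sec:p2}.

\section{Foldings that stay deep}\label{sec:deep}

Fix integers $q\ge1$ and $K\ge9$, and set $h=K^q$. A \emph{tile} is an interval $Q=[jK^i,(j+1)K^i]\subset[0,h]$, where $i,j$ are integers and $0\le i\le q$. Its length is $|Q|=K^i$. A tile is \emph{short} if $|Q|=1$, and \emph{long} otherwise. A long tile is the union of $K$ tiles of length $|Q|/K$, called its children.

We define an ordered multigraph $B$ by walking around the complete binary tree of height $h$. A binary word $y$ of length $h$ gives a single vertex $a_y=b_y$, called a \emph{leaf}, and we set $\mathcal B_y=(a_y)$. A shorter word $y$ gives two vertices $a_y$ and $b_y$, and we set
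\[\mathcal B_y=(a_y,\mathcal B_{y0},\mathcal B_{y1},b_y).\]
The vertices of $B$ are ordered as in $\mathcal B_\varnothing$. The edges come in \emph{bundles} of parallel edges. Each tile $Q=[s,t]$ contributes the following bundles, each with $|Q|2^{h-t}$ edges:
\medskip

\bls for each word $y'$ of length $t$, with prefix $y$ of length $s$, the bundles $(a_y,a_{y'})$ and $(b_{y'},b_y)$;

\bls if $Q$ is short, for each word $y$ of length $s$, the bundle $(b_{y0},a_{y1})$.
\medskip

Short tiles allow a path to visit two subtrees one after the other. Long tiles allow it to jump over damaged generations.

\begin{pro}\label{pro:B}
The multigraph $B$ has $m\le5qh2^h$ edges, and these are covered by $2q+2$ pages. After the deletion of at most $m/(80qK)$ edges, it still has a path with at least $2^{h/2}$ vertices.
\end{pro}

Replacing each vertex by a short sequence of expanders removes the parallel edges and the large degrees. Below, $\Delta$ is the absolute constant of Lemma \ref{lem:E}.

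\begin{pro}\label{pro:H}
For every $q\ge1$ and every large enough $K$, there is an ordered graph $H=H(K,q)$ with at most $4^{K^q}$ vertices, which is a union of $2q+2+2\Delta$ non-crossing matchings, and has the following property. After the deletion of at most a fraction $K^{-3}$ of its vertices, it still has a path with at least $2^{K^q/2}$ vertices.
\end{pro}

\begin{rem}
Deleting an edge is no more harmful than deleting its head. Proposition \ref{pro:H} therefore shows that the exponent of $K$ in Theorem \ref{theo:depth} has to grow linearly with $r$.
\end{rem}

\section{Segregators and Turing machines}\label{sec:seg}

\subsection{The size of segregators}

An \emph{ancestor} of a vertex $v$ is a vertex from which there is a path to $v$, including $v$ itself.

\begin{defi}
A set $J$ of vertices is an $M$-segregator of $G$ if every vertex of $G-J$ has at most $M$ ancestors in $G-J$. We denote by $\sigma_r(n,M)$ the least $s$ such that every $r$-pushdown graph with $n$ vertices has an $M$-segregator of size at most $s$.
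\end{defi}

\begin{theo}\label{theo:seg}
\begin{itemize}
\item[(i)] For every $r\ge1$ there is $C_r$ such that, for all $n$ and all $M\ge4$,
\[\sigma_r(n,M)\le \frac{C_r\,n}{(\log\log M)^{1/(4r+1)}}.\]
\item[(ii)] There are absolute constants $r_0$ and $C$ such that, for every $r\ge r_0$, every $M$ large enough in terms of $r$, and every $n\ge2M$,
\[\sigma_r(n,M)\ge \frac{n}{(\log\log M)^{C/r}}.\]
\end{itemize}
\end{theo}

Hence, for large fixed $r$, the optimal size is $n/(\log\log n)^{\Theta(1/r)}$ in the whole range $\sqrt n\le M\le n/2$.

\begin{OQ}
What is the exact exponent of $\log\log M$? Does a lower bound of the form (ii) already hold for $r=3$?
\end{OQ}

\subsection{Determinism versus nondeterminism}

\noindent{\bf Notation:} Machines have finitely many one-dimensional tapes, with one head each. The first tape initially holds the input. Time classes are defined up to constant factors, and $\DT_k$ refers to deterministic machines with $k$ tapes. The class $\ST(s)$ is defined by machines which make existential choices, then universal choices, and run for $O(s)$ steps on every branch.

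\begin{theo}\label{theo:speed}
Let $t(n)\ge n\log n$ be an integer-valued function whose binary value can be computed from $1^n$ in time $O(n)$. For every $k\ge1$,
\[\DT_k(t)\subseteq\ST\bigl(t/(\log\log t)^{1/(8k+1)}\bigr).\]
\end{theo}

\begin{theo}\label{theo:sep}
There are a language $U\in\NT(n)$ and a constant $c>0$ such that, for every $k\ge1$,
\[U\notin\DT_k\bigl(n(\log\log n)^{c/k}\bigr).\]
In particular, if $n\le t(n)\le n(\log\log n)^{o(1)}$, then $\NT(n)\not\subseteq\DT(t)$, and so $\DT(t)\ne\NT(t)$.
\end{theo}

\begin{OQ}
Can the exponent in Theorem \ref{theo:sep} be made independent of $k$? By Theorem \ref{theo:seg}(ii), this cannot come from a better segregator bound for general multi-pushdown graphs.
\end{OQ}

\section{Proofs}\label{sec:proofs}

\subsection{Some common ingredients}

\subsubsection{Chains of monotone expanders}

This part is used only for Proposition \ref{pro:H} and Theorem \ref{theo:seg}(ii).

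\begin{theo}[Bourgain \& Yehudayoff \cite{BY}]\label{theo:BY}
There are constants $c_0\in(0,1)$ and $\Delta_0$ such that, for every large enough $w$, some relation $R\subset[w]\times[w]$ is a union of $\Delta_0$ strictly increasing partial maps, and satisfies $|R(A)|\ge(1+c_0)|A|$ whenever $|A|\le w/2$.
\end{theo}

After increasing $\Delta_0$, this holds for all $w\ge1$, since the complete relation can be used for small $w$. The \emph{density} of a set $A$ in a finite set $V$ is $|A\cap V|/|V|$.

\begin{lem}\label{lem:E}
There is a constant $\Delta$ such that any two disjoint intervals of $w$ vertices can be joined by a union $E_w$ of $\Delta$ non-crossing matchings with the following property. If a subset of either side has density $\alpha$, its neighborhood has density at least $\min(4\alpha,7/8)$, and at least $1-(1-\alpha)/4$ if $\alpha>1/2$.
\end{lem}

\begin{proof}
Add to $R$ its inverse and the identity, and let $S=R^j$, where $(1+c_0)^j\ge4$. The relation $S$ is symmetric and reflexive. Every set $A$ satisfies $|S(A)|\ge4|A|$ or $|S(A)|>w/2$. If $|A|>w/2$ and $Y=[w]\setminus S(A)$, then $S(Y)$ is disjoint from $A$, so that $4|Y|\le|S(Y)|\le w-|A|$. Hence $S^2$ satisfies both bounds. It is a union of boundedly many strictly increasing partial maps. Reversing the order of one side turns each of them into a matching whose edges are pairwise nested.
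\end{proof}

A \emph{chain} of width $w$ in an ordered graph $G$ is a sequence of disjoint intervals of $w$ vertices, listed from left to right and called \emph{layers}, in which successive layers are joined by $E_w$. The edges of a chain are covered by $2\Delta$ non-crossing matchings, by treating even and odd steps separately.

Given a set $J$ of vertices, we write $\Anc(T)$ for the set of ancestors in $G-J$ of the vertices of $T$. We set $\ell(\delta)=2\lceil\log(1/\delta)\rceil$.

\begin{lem}\label{lem:chain}
Let $0<\delta\le1/8$, and let $J$ have density at most $\delta$ in each layer of a chain.
\begin{itemize}
\item[(i)] If a set disjoint from $J$ has density at least $\delta$ in some layer, then its ancestors in $G-J$ have density at least $1-2\delta$ in every layer at least $\ell(\delta)$ steps to the left. The same holds for its descendants, to the right.
\item[(ii)] Let $T$ be any set of at most $2^j$ vertices of $G-J$. If $\Anc(T)$ has density at least $3/4$ in some layer, then for some $v\in T$, the set $\Anc(\{v\})$ has density at least $3/4$ in every layer at least $j$ steps to the left.
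\end{itemize}
\end{lem}

\begin{proof}
In one step, a density $\alpha\ge\delta$ becomes at least
\begin{equation}\label{eq:step}
\min(4\alpha,7/8)-\delta\ \ge\ \min(3\alpha,3/4).
\end{equation}
After $\ell(\delta)/2$ steps the density is thus at least $3/4$, and it remains so. From then on, the missing density $\beta$ becomes at most $\beta/4+\delta$ at each step. After at least $\ell(\delta)/2$ further steps it is at most $\delta^2/4+4\delta/3\le2\delta$. This proves (i).

For (ii), the case $j=0$ follows from \eqref{eq:step}. If $j\ge1$, split $T$ into two sets of size at most $2^{j-1}$. The ancestors of one of them have density at least $3/8$ in the given layer. By \eqref{eq:step}, they have density at least $3/4$ in the next layer to the left, and we conclude by induction.
\end{proof}

\subsubsection{Computations as folded lines}

Consider $Nb$ steps of a $k$-tape machine. Cut the time into $N$ \emph{blocks} of $b$ steps, and each tape into \emph{segments} of $b$ cells. The \emph{computation graph} has the blocks as vertices. It contains the spine, and an edge $(u,v)$ whenever some segment is scanned during $u$ and during $v$, but in no block in between. The following fact is classical \cite{PPST}.

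\begin{lem}\label{lem:comp}
Each block scans at most two segments of each tape, and the computation graph is a $2k$-pushdown graph.
\end{lem}

\begin{proof}
Fix a tape. The cells scanned during block $v$, together with the last cell scanned before, lie in an interval of $b+1$ cells. Such an interval meets at most two segments. This proves the first claim. It also shows that, for $v\ge2$, at most one segment is scanned during $v$ but not during $v-1$. So this tape creates at most one non-spine edge with head $v$.

Let $(u,v)$ be a non-spine edge created by a segment $s$. During the blocks strictly between $u$ and $v$, the head stays on one side of $s$. Assign the edge to the corresponding pair (tape, side). Suppose that $(u,v)$ and $(u',v')$, with segments $s$ and $s'$, are assigned to the right side of the same tape, and that $u<u'<v<v'$. Then $u<u'<v$ gives $s'>s$, while $u'<v<v'$ gives $s>s'$, which is absurd. The left side is symmetric.
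\end{proof}

\subsection{Proofs of Propositions \ref{pro:tree} and \ref{pro:forests}}\label{sec:p1}

\begin{proof}[Proof of Proposition \ref{pro:tree}]
Consider a stage of the merging process with $p\ge2$ intervals. Call two intervals \emph{adjacent} if an edge joins them. The adjacencies due to one page form a non-crossing graph on $p$ ordered points, since a crossing between four distinct intervals would come from a crossing of edges. Such a graph has at most $p-2$ edges between non-consecutive points. There are thus at most $r(p-2)$ adjacencies between non-consecutive intervals.

Take $\lfloor p/2\rfloor$ disjoint pairs of consecutive intervals. One of these pairs is involved in at most $2r(p-2)/\lfloor p/2\rfloor<4r$ of these adjacencies, and we merge it. The new node $I'$ is adjacent to at most $(4r-1)+2=D$ intervals of the current partition.

Build the whole tree by this rule. Let $I\to I'$ be an arc of $\Gamma$, witnessed by an edge $e$. Since $\nu(e)=I\supsetneq I'$, the edge $e$ has exactly one end in $I'$. Its other end lies in one of the at most $D$ intervals $Y$ that were adjacent to $I'$ when $I'$ was created. A node meeting both $I'$ and $Y$ contains both, so $I$ is the smallest node containing $I'\cup Y$. Hence $I$ is determined by $Y$.
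\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:forests}]
Each $\Gamma_j$ has the following property:
\begin{equation}\label{eq:clique}
\text{if } I_1\to I' \text{ and } I_2\to I' \text{ are arcs and } I_1\supsetneq I_2,\text{ then } I_1\to I_2 \text{ is an arc.}
\end{equation}
For $\Gamma_1$ this follows from \eqref{eq:Gamma}, because an end lying in $I'$ also lies in $I_2$. The property passes from $\Gamma_j$ to $\Gamma_{j+1}$, because the three nodes then have the same label $\lambda_j$.

We prove the claim on labels by induction on the head $I'$ of the arc, from large to small. Let $I^*$ be the parent of $I'$ in $F_j$, so that $\lambda_j(I')=\lambda_j(I^*)+1$. If $I=I^*$, we are done. Otherwise $I^*\supsetneq I$, and $I^*\to I$ is an arc of $\Gamma_j$ by \eqref{eq:clique}. By induction, $\lambda_j(I)-\lambda_j(I^*)\in\{0,1\}$, and therefore $\lambda_j(I')-\lambda_j(I)\in\{0,1\}$.

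Finally, the arc from the parent of a node in $F_j$ is not kept in $\Gamma_{j+1}$. Every positive in-degree thus drops at each iteration, and $\Gamma_{D+1}$ has no arcs.
\end{proof}

\subsection{Proofs of Theorems \ref{theo:depth} and \ref{theo:seg}(i)}\label{sec:p2}

\begin{proof}[Proof of Theorem \ref{theo:depth}]
For each $j\in[D]$, choose a residue $\rho_j$ modulo $K$ such that at most $m/K$ edges $e$ satisfy $\lambda_j(\nu(e))\equiv\rho_j$. Call a node $I$ \emph{alive} if $\lambda_j(I)\not\equiv\rho_j$ for all $j\in[D]$. Delete every edge $e$ for which $\nu(e)$ is not alive. At most $Dm/K$ edges are deleted.
\medskip

\bls \emph{A path of alive nodes in $\Gamma_j$ has at most $K^{D+1-j}$ nodes.} This is true for $j=D+1$, since there are no arcs. Let $j\le D$. Along such a path, $\lambda_j$ moves by steps $0$ or $+1$ and avoids one residue class, so it takes fewer than $K$ values. The nodes with a given value form a subpath, which is a path of $\Gamma_{j+1}$. The claim follows by downward induction.
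\medskip

\bls For a path $P$ of $G$ with at least one edge, let $\nu(P)$ be the smallest node containing all its vertices. \emph{If $P$ survives and has at least $2^{i-1}$ edges, then $\Gamma$ has a path of $i$ alive nodes starting at $\nu(P)$.}

Indeed, $\nu(P)$ was created by merging two intervals, and $P$ meets both of them. Since $P$ is increasing, exactly one of its edges $e$ goes from the left interval to the right one. We have $\nu(e)=\nu(P)$, so $\nu(P)$ is alive. This settles the case $i=1$. If $i\ge2$, removing $e$ leaves two subpaths, one of which, $P'$, has at least $2^{i-2}$ edges. The node $\nu(P')$ is strictly contained in $\nu(P)$ and contains an end of $e$. Hence $\nu(P)\to\nu(P')$ is an arc, and the induction hypothesis applies to $P'$.
\medskip

A surviving path with $2^{K^D}$ edges would give a path of $K^D+1$ alive nodes in $\Gamma_1$, contradicting the first point.
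\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:seg}(i)]
We may assume that $M$ is large in terms of $r$. An $r$-pushdown graph has in-degrees at most $r+1$. Apply Theorem \ref{theo:depth} with $K=\lfloor(\log\log_{r+1}M)^{1/D}\rfloor$, and let $J$ be the set of heads of the deleted edges. Then $|J|\le D(r+1)n/K$. In $G-J$, the number of ancestors of a vertex is at most
\[\sum_{0\le i<2^{K^D}}(r+1)^i\le(r+1)^{2^{K^D}}\le M.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{pro:B}}

The tiles of a given length contribute $2h2^h$ edges of the first kind, and there are $h2^{h-1}$ edges of the second kind. So $m=(2q+5/2)h2^h\le5qh2^h$.
\medskip

\bls \emph{Pages.} Take two edges $(a_y,a_{y'})$ and $(a_z,a_{z'})$ coming from tiles of the same length. If $|y|=|z|$, they have the same tail or lie in disjoint intervals. If $|y|<|z|$, then $|y'|\le|z|$, whereas all the vertices strictly between $a_z$ and $a_{z'}$ are indexed by words longer than $z$. In both cases the edges do not cross. The edges $(b_{y'},b_y)$ are treated symmetrically. The edges $(b_{y0},a_{y1})$ join consecutive vertices and cross nothing. This gives $2(q+1)$ pages.
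\medskip

\bls \emph{A tiling that is good for many leaves.} At most $h2^h/(16K)$ edges are deleted. A bundle is \emph{destroyed} if all its edges are deleted. Let $x\in\{0,1\}^h$, let $Q=[s,t]$ be a tile, and let $y,y'$ be the prefixes of $x$ of lengths $s,t$. We say that $Q$ is \emph{broken for $x$} if $(a_y,a_{y'})$ or $(b_{y'},b_y)$ is destroyed, or if $Q$ is short and $(b_{y0},a_{y1})$ is destroyed.

A bundle of $Q$ has $|Q|2^{h-t}$ edges, and its destruction breaks $Q$ for at most $2\cdot2^{h-t}$ words. Hence
\[\sum_x\ \sum_{Q\text{ broken for }x}|Q|\le\frac{h2^h}{8K}.\]
For at least half of the words $x$, the inner sum is at most $h/(4K)$.

For such an $x$, the tile $[0,h]$ is unbroken. Start from it, and as long as possible replace a long tile by its children if none of them is broken. We obtain a tiling of $[0,h]$ by unbroken tiles, in which every long tile has a broken child. The long tiles of this tiling thus have total length at most $K\cdot h/(4K)=h/4$.

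A tiling is determined by its long tiles, and there are at most $h/(K-1)\le h/8$ long tiles in all. Therefore some set $X$ of at least $2^{h-1-h/8}$ of these words produce the same tiling $\pi$.
\medskip

\bls \emph{A long path.} Let $X_y$ be the set of words of $X$ with prefix $y$. For an endpoint $s$ of a tile of $\pi$, let $\mu(s)$ be the total length of the long tiles of $\pi$ inside $[s,h]$. We claim that if $|y|=s$ and $X_y\ne\varnothing$, then some surviving path from $a_y$ to $b_y$ visits at least $|X_y|2^{-\mu(s)}$ leaves.

This is clear for $s=h$. Otherwise let $Q=[s,t]$ be the next tile of $\pi$, and assume the claim at $t$. If $Q$ is long, choose an extension $y'$ of $y$ of length $t$ with $|X_{y'}|\ge|X_y|2^{-|Q|}$, and follow $a_y\to a_{y'}\leadsto b_{y'}\to b_y$. If $Q$ is short and only one child $y'$ of $y$ has $X_{y'}\neq\varnothing$, follow the same route. In the remaining case, follow
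\[a_y\to a_{y0}\leadsto b_{y0}\to a_{y1}\leadsto b_{y1}\to b_y.\]
The bundles used are not destroyed, because $Q$ is unbroken for every word of $X$. This proves the claim.

For $s=0$ we get a path through at least $2^{h-1-h/8-h/4}\ge2^{h/2}$ leaves. \hfill$\Box$

\subsection{Proof of Proposition \ref{pro:H}}

Let $\delta=1/(800qK)$ and $\ell=\ell(\delta)$. Replace each vertex $v$ of $B$, of total degree $w_v$, by a chain of $\ell+1$ consecutive layers of width $w_v$. Replace each edge $(u,v)$ of $B$ by an edge from the last layer of $u$ to the first layer of $v$, using distinct ends for distinct edges. In a last layer, the edges with farther heads come first. In a first layer, the edges with nearer tails come first. Parallel edges are made nested.

With these rules, two edges that had a common end become nested or disjoint. Each page of $B$ thus becomes a non-crossing matching, and the chains need $2\Delta$ more. The resulting graph $H$ has $|H|=2m(\ell+1)$ vertices, which is at most $4^h$ for large $K$.

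Let $J$ be a set of at most $K^{-3}|H|$ vertices. For large $K$ we have $|J|\le\delta^2m$. Call $v$ \emph{damaged} if its chain contains more than $\delta w_v$ vertices of $J$. The degrees of the damaged vertices sum to at most $\delta m$.

For $z\notin J$, let $f(z)$ be the largest number of vertices of a path of $H-J$ ending at $z$. For an undamaged $v$, let $\varphi(v)\ge1$ be the largest integer such that at least $\delta w_v$ vertices of its first layer are outside $J$ and satisfy $f\ge\varphi(v)$. Then:
\medskip

\bls all but at most $2\delta w_v$ vertices of the first layer are outside $J$ and satisfy $f\le\varphi(v)$, by maximality;

\bls all but at most $2\delta w_v$ vertices of the last layer are outside $J$ and satisfy $f>\varphi(v)$, by Lemma \ref{lem:chain}(i).
\medskip

Delete from $B$ the edges incident to a damaged vertex, and those whose copy in $H$ has one of these exceptional vertices as an end. Since $\sum_vw_v=2m$, at most $9\delta m\le m/(80qK)$ edges are deleted. If a surviving edge $(u,v)$ has the copy $(z,z')$, then
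\[\varphi(u)<f(z)<f(z')\le\varphi(v).\]
So $\varphi$ increases strictly along the path given by Proposition \ref{pro:B}. Hence $\varphi$, and therefore $f$, takes a value at least $2^{h/2}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{theo:seg}(ii)}

Fix $q\ge1$. We first treat the case $n=2M$, with $n$ large in terms of $q$. Set
\[K=\bigl\lceil(3\log\log n)^{1/q}\bigr\rceil,\qquad w=\lfloor n/K^2\rfloor,\qquad\delta=K^{-4},\qquad\ell=\ell(\delta).\]
Then $K^q\le4\log\log n$, so $H(K,q)$ and $H(K,1)$ have at most $(\log n)^8\le w$ vertices.
\medskip

\bls \emph{The graph.} To \emph{implant} an ordered graph $H$ in an interval $V$ of $w$ vertices, choose in $V$ consecutive intervals of $W=\lfloor w/|H|\rfloor$ vertices, one for each vertex of $H$ and in the same order. We call them \emph{fibers}. For each edge of $H$, join the two corresponding fibers by $E_W$. Note that $|H|W\ge w/2$, and that a non-crossing matching of $H$ gives $\Delta$ non-crossing matchings.

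Take in $[n]$ a chain of $K^2$ layers of width $w$, numbered $V_0,V_1,\dots$ \emph{from right to left}. Implant $H(K,q)$ in $V_0$ and $H(K,1)$ in $V_\ell$, and add the spine. The two implants lie in disjoint intervals and can share their pages. We obtain an $r(q)$-pushdown graph $G$, where
\[r(q)=\Delta(2q+4+2\Delta).\]
Let $J$ be any set of at most $\delta w$ vertices. We will find a vertex with more than $n/2$ ancestors in $G-J$.
\medskip

\bls {\bf Claim.} \emph{Let $H=H(K,q')$ be implanted in $V$, and let $L=\lceil2^{K^{q'}/2}\rceil$. Suppose that $|T|\le2^{L-1}$, and that $\Anc(T)$ has density at least $1-2\delta$ in $V$. Then there is $T'\subset T$ with $|T'|\le|H|$ such that $\Anc(T')$ has density at least $\delta$ in $V$.}

Call a vertex of $H$ \emph{good} if $\Anc(T)$ has density at least $7/8$ in its fiber. The number of other vertices is at most $16\delta w/W\le32\delta|H|\le|H|/(2K^3)$. Let $Y$ be the set of first vertices of the paths of $H$ made of $L$ good vertices. Deleting $Y$ and the vertices that are not good leaves no path with $L$ vertices. By Proposition \ref{pro:H}, $|Y|\ge|H|/(2K^3)$.

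For $y\in Y$, the fibers along such a path starting at $y$ form a chain with $L$ layers. Since $J$ is disjoint from $\Anc(T)$, it has density at most $1/8$ in each of them. By Lemma \ref{lem:chain}(ii), some $v_y\in T$ has at least $3W/4$ ancestors in the fiber of $y$. The set $T'=\{v_y:y\in Y\}$ then has at least $3w/(16K^3)\ge\delta w$ ancestors in $V$. This proves the claim.
\medskip

\bls \emph{Three reductions.} Start from $T_0=V_0\setminus J$. Since $2^{K^q/2}\ge(\log n)^{3/2}$, the claim applies in $V_0$. It gives a set $T_1$ of size at most $4^{K^q}$. By Lemma \ref{lem:chain}(i), $\Anc(T_1)$ has density at least $1-2\delta$ in $V_\ell$.

Since $2K^q\le2^{K/2}-1$ for large $K$, the claim now applies in $V_\ell$. It gives a set $T_2$ of size at most $4^K$, and $\Anc(T_2)$ has density at least $1-2\delta$ in $V_{2\ell}$.

Finally, by Lemma \ref{lem:chain}(ii), the ancestors of a single vertex of $T_2$ have density at least $3/4$ in every $V_i$ with $i\ge2\ell+2K$. As $\ell=O(\log K)$, their number is at least $(3/4-o(1))n>M$. Every $M$-segregator of $G$ therefore has more than $\delta w\ge n/(2K^6)$ vertices.
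\medskip

\bls \emph{General $n$ and $r$.} For $n\ge2M$, place $\lfloor n/(2M)\rfloor$ copies of the graph on $2M$ vertices side by side, and complete the spine. With $K$ defined from $2M$ as above, we get, for $r\ge r(q)$ and large $M$,
\[\sigma_r(n,M)\ge\frac n{4K^6}\ge\frac n{(\log\log M)^{7/q}}.\]
If $r$ exceeds an absolute constant, then $q=\lfloor r/(4\Delta)\rfloor$ satisfies $r(q)\le r$ and $q\ge r/(8\Delta)$. The result follows with $C=56\Delta$. \hfill$\Box$

\subsection{Proof of Theorem \ref{theo:speed}}

After multiplying $t$ by a constant, we may assume that the given machine halts within $t$ steps, and then stays idle. Let $N=\lceil t^\eta\rceil$ for a small rational $\eta>0$, and let $b=\lceil t/N\rceil$ and $M=\lfloor N^{1/4}\rfloor$. Write $g=(\log\log t)^{1/(8k+1)}$. By Lemma \ref{lem:comp} and Theorem \ref{theo:seg}(i), the computation graph has an $M$-segregator of size at most $C'N/g$, for some constant $C'$.
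\medskip

\bls \emph{Existential phase.} We guess a \emph{skeleton}. It gives the state and the head positions at each block boundary, and lists for each block the segments that it scans, at most two per tape. The skeleton determines a graph $G$ with in-degrees at most $2k+1$. We also guess a set $J$ of $O(N/g)$ blocks and, for each $u\in J$, the contents at the end of $u$ of the segments listed for $u$. The whole guess has length $O(N\log t+t/g)$.

We check that the skeleton has the correct initial state and head positions, that it ends in the accepting state, and that $J$ is an $M$-segregator of $G$.
\medskip

\bls \emph{Universal phase.} We choose a block $v$. Let $A$ consist of $v$ and of the ancestors in $G-J$ of its in-neighbors outside $J$. Then $|A|=O(M)$, and every in-neighbor of a block of $A$ belongs to $A\cup J$.

We simulate the blocks of $A$ in increasing order. A block starts from the state and head positions given by the skeleton. The contents of each of its segments are those left by the last earlier block listing this segment. They have been guessed if that block is in $J$, and already computed otherwise. If there is no such block, they are the initial contents. We reject if a simulated block disagrees with the skeleton, or if $v\in J$ and the result of $v$ differs from the guessed contents. Otherwise we accept.
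\medskip

\bls \emph{Correctness.} If the machine accepts, the true data pass all the tests. Conversely, suppose that a guess passes all the tests and is correct for the blocks before $v$. The test of $v$ then starts from the true state and positions, and from the true contents of the listed segments. So the guess is correct for $v$ as well. By induction the whole guess is correct, and the machine accepts.
\medskip

\bls \emph{Time.} The computations on the skeleton and on $G$ take time $(N\log t)^{O(1)}$, which is $O(\sqrt t)$ if $\eta$ is small enough. They include the preparation of two bit masks, marking the $O(M)$ guessed segments and the $O(M)$ input segments that are needed. One pass over the guess and one pass over the input copy these segments into a table, in time $O(t/g+n+Mb)$.

The table, to which we append the results of the simulated blocks, always has length $O(Mb)$. Each block requires $O(1)$ passes over it and $O(b)$ further steps. The simulation thus takes time $O(M^2b)=O(t/\sqrt N)$. Since $t\ge n\log n$, the total time is $O(t/g)$. \hfill$\Box$

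\subsection{Proof of Theorem \ref{theo:sep}}

We use the tape reduction theorem of Book, Greibach and Wegbreit \cite{BGW}: a language accepted in time $s(n)\ge n$ by a nondeterministic multitape machine is accepted in time $O(s(n))$ by a nondeterministic machine with an input tape and two work tapes.

Let $U$ be the set of triples $(\mathcal N,x,1^m)$, where $\mathcal N$ is the code of a nondeterministic three-tape machine over a fixed alphabet which accepts $x$ within $m/|\mathcal N|$ steps. One step of $\mathcal N$ can be simulated in time $O(|\mathcal N|)$, so $U\in\NT(n)$.

Let $\Lambda(n)=\lceil\log\log(n+4)\rceil$, and $s_\beta(n)=\lceil n^2\Lambda(n)^\beta\rceil$ for rational $\beta$. Suppose that $U\in\DT_k(n\Lambda(n)^\gamma)$ for some rational $\gamma>0$.
\medskip

\bls \emph{Removing one quantifier.} By tape reduction, a language of $\NT(s_\beta)$ reduces to $U$ by a map $x\mapsto(\mathcal N,x,1^m)$, where $\mathcal N$ is fixed and $m$ is a constant multiple of $s_\beta(|x|)$. Two extra tapes suffice to compute this map in time $O(m)$. Indeed, the binary value of $m$ is obtained from that of $|x|$ in polylogarithmic time on one tape, and is then counted down. The same applies with a linear time bound in place of $s_\beta$. Hence
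\begin{equation}\label{eq:slow}
\NT(n)\subseteq\DT(n\Lambda(n)^\gamma),\qquad\NT(s_\beta)\subseteq\DT_{k+2}(s_{\beta+\gamma}).
\end{equation}

\bls \emph{Removing two quantifiers.} Take a machine for a language of $\ST(s_\beta)$. Consider the pairs $(x,y)$, where $y$ is a list of existential choices padded to a length proportional to $s_\beta(|x|)$, for which some universal branch rejects. These pairs form a language of $\NT(n)$. By \eqref{eq:slow}, we can guess $y$ and then decide deterministically, in time $O(s_{\beta+\gamma}(|x|))$, whether all the branches accept. Using \eqref{eq:slow} again,
\begin{equation}\label{eq:slow2}
\ST(s_\beta)\subseteq\NT(s_{\beta+\gamma})\subseteq\DT_{k+2}(s_{\beta+2\gamma}).
\end{equation}

\bls \emph{Diagonalization.} Consider the following machine. It reads its input, of length $n$, as the padded code of a deterministic machine $\mathcal M$ with $k+2$ tapes. It spends $n^2$ of its own steps simulating $\mathcal M$ on this input, and accepts if and only if $\mathcal M$ has rejected by then.

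This machine uses one tape for each tape of $\mathcal M$, and a bounded number of further tapes for the input, the code, the state and a unary clock. Its language $\mathcal L$ thus belongs to $\DT_{k+k_0}(n^2)$, for an absolute constant $k_0$. The simulation is slower than $\mathcal M$ by a factor depending only on $\mathcal M$. Therefore no machine with $k+2$ tapes decides $\mathcal L$ in time $o(n^2)$.
\medskip

Let $\alpha=1/(8(k+k_0)+1)$. Theorem \ref{theo:speed} and \eqref{eq:slow2} give
\[\mathcal L\in\ST(s_{-\alpha})\subseteq\DT_{k+2}(s_{2\gamma-\alpha}).\]
This is a contradiction if $2\gamma<\alpha$. For $c=1/(20(k_0+1))$, the value $\gamma=c/k$ satisfies this inequality for every $k\ge1$, which proves the first assertion. The second one follows, since every machine has some finite number of tapes. \hfill$\Box$

\end{document}
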